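\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\from}{\colon\thinspace}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bN}{\mathbb{N}}

\title[Global stability on boundary spheres]{Global stability and instability for hyperbolic groups acting on boundary spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

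\begin{document}

\begin{abstract}
Let $G$ be a hyperbolic group with boundary $S^n$. Mann and Manning proved that small perturbations of the boundary action are semi-conjugate to it. We show that when $G$ is a Coxeter group, this holds on the entire connected component of the boundary action in $\Hom(G,\Homeo(S^n))$. We also show that the corresponding statement for all $G$, known when $n=1$, is false for every $n\ge 2$.
\end{abstract}

\maketitle

\section{Introduction}

Mostow rigidity turns the local rigidity of a cocompact lattice in $\Isom(\bH^{n+1})$, $n\ge2$, into a global statement. The action of such a lattice on the sphere at infinity also has a local rigidity property among actions by homeomorphisms, as does the boundary action of any hyperbolic group. This paper asks whether that property has a global form.

Let $G$ be a hyperbolic group with $\partial G=S^n$, $n\geq 1$, and let $\rho_0\from G\to\Homeo(S^n)$ be the boundary action. An action $\rho$ of $G$ on $S^n$ has $\rho_0$ as a \emph{factor} if $h\rho(g)=\rho_0(g)h$ for all $g\in G$ and some continuous surjection $h\from S^n\to S^n$, called a \emph{semi-conjugacy}. We call $h$ a \emph{cellular semi-conjugacy} if it is moreover a uniform limit of orientation-preserving homeomorphisms. Mann and Manning \cite{MM} proved that $\rho_0$ is a factor of every action in some neighborhood of $\rho_0$ in $\Hom(G,\Homeo(S^n))$. We say that $\rho_0$ is \emph{globally stable} if it is a factor of every action in its connected component.

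\begin{theorem}[Global stability]\label{thm:main}
Let $G$ be a hyperbolic group with boundary $S^n$ which contains a Coxeter group with finite index. Then its boundary action is globally stable. In fact, the connected component of $\rho_0$ in $\Hom(G,\Homeo(S^n))$ is open and path connected, and consists exactly of the actions $\rho$ which admit a cellular semi-conjugacy to $\rho_0$. The cellular semi-conjugacy is unique and depends continuously on $\rho$.
\end{theorem}

One would like to drop the hypothesis on $G$. For $n=1$ global stability does hold for every $G$ \cite{Matsumoto, MMW}. Our second result shows that this happens in no other dimension.

\begin{theorem}[Global instability]\label{thm:fail}
For every $n\ge2$ there is a closed hyperbolic $(n+1)$--manifold, with fundamental group $G$, and a path $\rho_t$ in $\Hom(G,\Homeo(S^n))$ starting at the boundary action $\rho_0$, such that neither of $\rho_0,\rho_1$ is a factor of the other. One can take $G$ to have finite index in any prescribed group of one of the following kinds:
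\begin{enumerate}
\item\label{it:three} a cocompact lattice in $\Isom(\bH^3)$;
\item\label{it:refl} a cocompact discrete reflection group in $\Isom(\bH^{n+1})$;
\item\label{it:arith} a cocompact arithmetic lattice of simplest type in $\Isom(\bH^{n+1})$.
\end{enumerate}
\end{theorem}

In particular, for $n\ge 2$ every cocompact reflection group in $\bH^{n+1}$ has a globally stable boundary action, and has a finite index subgroup whose boundary action is not globally stable. Unlike local stability, global stability is sensitive to passing to finite covers.

\subsection*{History and related results}
Local stability under $C^0$ perturbations was proved by Bowden and Mann \cite{BM} for fundamental groups of closed negatively curved manifolds, by Mann and Manning \cite{MM} for groups with sphere boundary, and by Mann, Manning and Weisman \cite{MMW} for all hyperbolic groups. Gromov had outlined an approach in \cite[8.5.Y]{Gromov}. Doucha \cite{Doucha} strengthened stability to the shadowing property. There are versions for relatively hyperbolic groups \cite{MMW2}, for uniform lattices in higher rank \cite{CINS}, for lattices in Euclidean buildings \cite{NW}, and for meandering-hyperbolic actions \cite{Kim}. These theorems concern small perturbations.

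The global results for boundary actions of hyperbolic groups that we know of are on the circle. They begin with Matsumoto's theorem \cite{Matsumoto} on surface group actions with maximal Euler number. Mann \cite{Mann} treated lifts to finite covers of the circle, and \cite[Theorem 1.3]{MMW} covers all hyperbolic groups with circle boundary. To our knowledge, Theorems \ref{thm:main} and \ref{thm:fail} give the first examples with $n\ge2$ where global stability is shown to hold, and the first where it is shown to fail.

Several ingredients come from earlier work. The openness in Theorem \ref{thm:main} is a formal consequence of \cite{MMW}; the new point is closedness. The splitting in Lemma \ref{lem:split} adapts Davis' computation of the homology of a space with a reflection group action \cite{Davis87}. The proof of Theorem \ref{thm:fail} starts from the Cannon--Thurston action \cite{CT}, which Bowden and Mann \cite[Section 4]{BM} used to produce small perturbations that are not conjugate to $\rho_0$. It then uses a blow-up in the style of Denjoy, as do examples in \cite{BM} and \cite{CINS}.

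\subsection*{Scope}
Theorem \ref{thm:main} applies to the reflection group of every compact Coxeter polytope in $\bH^{n+1}$. Such polytopes exist for all $n\le 7$; see \cite{Bugaenko} for the highest dimensions. It also applies to Coxeter groups with sphere boundary which are not quasi-isometric to any symmetric space, such as those in \cite{LM}. However, hyperbolic Coxeter groups with sphere boundary exist only in boundedly many dimensions \cite{JS}. We do not classify the groups with globally stable boundary action. In particular, we do not know whether there is one in every dimension, or a torsion-free one with $n\geq 2$.

\subsection*{Outline}
Section \ref{sec:background} collects background and shows that the actions with a cellular semi-conjugacy form an open, path connected set. To see that this set is closed for a Coxeter group, we take a convergent sequence $\rho_k\to\rho$ in it and prove that the semi-conjugacies are equicontinuous.

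Section \ref{sec:walls} shows that finite reflection subgroups act under each $\rho_k$ with the usual pattern of walls and chambers. Section \ref{sec:fixed} deduces that a point fixed by such a subgroup under $\rho$ is a limit of points fixed by it under $\rho_k$. In Section \ref{sec:equi} we show that if equicontinuity fails at $y$, then every finite reflection subgroup fixing $y$ under $\rho$ is contained in a larger one. This is absurd, and Theorem \ref{thm:main} follows.

Section \ref{sec:fail}, which depends only on Section \ref{sec:background}, proves Theorem \ref{thm:fail}. We deform the boundary action of a fibered $3$--manifold group until it has a fixed point, and carry this deformation up one dimension at a time through totally geodesic hypersurfaces.

\section{Background}\label{sec:background}

\subsection{Setup}
We identify $\partial G$ with the round sphere $S^n$, and write $d$ both for the round metric and for the uniform metric on maps to $S^n$. The space $\Hom(G,\Homeo(S^n))$ is metrizable, and $\rho_k\to\rho$ means that $\rho_k(g)\to\rho(g)$ uniformly for each $g$. We abbreviate $\rho_0(g)\xi$ to $g\xi$. Coefficients are in $\bF_2$ unless stated otherwise, and the cohomology of a compact space is its \v Cech (equivalently, sheaf) cohomology. A space is \emph{acyclic} if it has the cohomology of a point; in particular it is then nonempty.

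A map between compact metric spaces is a \emph{near-homeomorphism} if it is a uniform limit of homeomorphisms. The point preimages of a near-homeomorphism $h\from S^n\to S^n$ are acyclic. Indeed, if $\varphi$ is a homeomorphism with $d(\varphi,h)<\epsilon$, then $\varphi^{-1}(\overline B_{2\epsilon}(\xi))$ is a neighborhood of $h^{-1}(\xi)$ contained in $h^{-1}(\overline B_{3\epsilon}(\xi))$. So $h^{-1}(\xi)$ has a neighborhood basis of closed topological balls.

\subsection{Cellular semi-conjugacies}
Let $\cE(G)\subset\Hom(G,\Homeo(S^n))$ be the set of actions that admit a cellular semi-conjugacy to $\rho_0$. We use local stability in the following form.

\begin{theorem}[{\cite[Theorem 1.1 and Corollary 1.2]{MMW}}]\label{thm:local}
For any hyperbolic group $G$ with sphere boundary, $\cE(G)$ contains a neighborhood of $\rho_0$.
\end{theorem}

\begin{proposition}\label{prop:open}
For any hyperbolic group $G$ with sphere boundary, $\cE(G)$ is open and path connected.
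\end{proposition}

\begin{proof}
The set $\cE(G)$ is invariant under conjugation by $\Homeo_+(S^n)$. Let $\rho\in\cE(G)$ have cellular semi-conjugacy $h$. For a homeomorphism $\varphi$ we have
\begin{equation}\label{eq:conj}
d(\varphi\rho(g)\varphi^{-1},\rho_0(g))=d(\varphi\rho(g),\rho_0(g)\varphi)\longrightarrow 0\quad\text{as }\varphi\to h.
\end{equation}
By Theorem \ref{thm:local}, some conjugate of $\rho$ by an element of $\Homeo_+(S^n)$ is an interior point of $\cE(G)$. Hence so is $\rho$.

Choose $\varphi_i\to h$ in $\Homeo_+(S^n)$ with $\varphi_0=\id$. Then $\varphi_{i+1}\varphi_i^{-1}\to\id$. The group $\Homeo_+(S^n)$ is path connected, by the stable homeomorphism theorem (see \cite{Kirby,Quinn}), and locally contractible \cite{EK}. So there are paths $\psi_{i,t}$, $t\in[0,1]$, from $\id$ to $\varphi_{i+1}\varphi_i^{-1}$ whose diameters tend to zero. Setting $\varphi_{i+t}=\psi_{i,t}\varphi_i$ gives a continuous family with $\varphi_t\to h$ as $t\to\infty$. By \eqref{eq:conj}, the conjugates $\varphi_t\rho\varphi_t^{-1}$, together with their limit $\rho_0$, form a path in $\cE(G)$.
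\end{proof}

\subsection{Periodic homeomorphisms}
We need three classical results of Smith and Newman; see \cite[Chapters III and V]{Borel} and \cite[Chapter III]{Bredon}.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The fixed set of an involution of a compact, finite-dimensional, acyclic metric space is acyclic.
\item\label{S2} The fixed set of an involution of $S^n$ is empty or has the cohomology of a sphere. By Alexander duality, its complement has at most two components.
\item\label{S3} The fixed set of a nontrivial homeomorphism of $S^n$ of finite order is nowhere dense. If the homeomorphism preserves orientation, this set separates no connected open subset of $S^n$.
\end{enumerate}
The second part of \ref{S3} follows by duality from the fact that the fixed set of an orientation-preserving homeomorphism of prime order $p$ is an $\bF_p$--cohomology manifold of dimension at most $n-2$.

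\subsection{Coxeter groups}\label{ss:coxeter}
Let $W$ be a hyperbolic Coxeter group, with length function $\ell$. A \emph{reflection} is a conjugate of a Coxeter generator, and a \emph{reflection subgroup} is a subgroup generated by a possibly empty set of reflections. Finite subgroups of $W$ have bounded order.

We recall the standard properties of the Davis complex $\Sigma$; see \cite{DavisBook}. It is a proper CAT(0) space on which $W$ acts properly and cocompactly by isometries. It is therefore Gromov hyperbolic, and $\partial\Sigma=\partial W$. The fixed set $\Sigma^r$ of a reflection $r$ is its \emph{wall}. This is a convex set, and its complement has two components, which $r$ exchanges. The walls form a locally finite family and cut $\Sigma$ into compact chambers, permuted simply transitively by $W$. Fix a point $o$ of the fundamental chamber lying on no wall. Then $\Sigma^r$ separates $o$ from $wo$ if and only if $\ell(rw)<\ell(w)$, and exactly $\ell(w)$ walls do so.

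Let $\beta_r$ be the signed distance to $\Sigma^r$, with $\beta_r(o)>0$. It is $1$--Lipschitz and $|\beta_r|$ is convex. Define
\[
\Lambda_r=\fix(\rho_0(r)),\qquad U_r^\pm=\{\xi\in\partial W\mid \beta_r\to\pm\infty\text{ along geodesic rays to }\xi\}.
\]
Suppose a ray $c$ to $\xi$ starts on $\Sigma^r$. It lies in $\Sigma^r$ exactly when $\xi\in\Lambda_r$, and by convexity
\begin{equation}\label{eq:side}
\xi\in U_r^\pm\iff \pm\beta_r(c(t))>0\text{ for some }t>0.
\end{equation}
Hence $\partial W=U_r^+\sqcup\Lambda_r\sqcup U_r^-$, and the sets $U_r^\pm$ are open and exchanged by $r$.

By a theorem of Deodhar and Dyer (see \cite[Theorem 3.3]{Dyer}), each reflection subgroup $P$ has a \emph{canonical generating set} $T$, consisting of reflections, such that $(P,T)$ is a Coxeter system and, for $w\in P$ and $s\in T$,
\begin{equation}\label{eq:dyer}
\ell_T(sw)<\ell_T(w)\iff \Sigma^s\text{ separates $o$ from $wo$}.
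\end{equation}
We write $P_A$ for the subgroup generated by $A\subset T$, and recall that $P_A\cap P_{T-A}$ is trivial.

The next lemma is what allows us to enlarge finite subgroups.

\begin{lemma}\label{lem:enlarge}
Let $\xi\ne\eta$ be points of $\partial W$, and let $P<W$ be a finite subgroup fixing $\xi$. There is a reflection $u$ such that $\langle P,u\rangle$ is finite, one of $\xi,\eta$ lies in $U_u^+$, and the other lies in $U_u^-$.
\end{lemma}

\begin{proof}
The group $P$ fixes a point $p\in\Sigma$, so it fixes the ray $c$ from $p$ to $\xi$ pointwise. Choose $\delta$ so that triangles with vertices in $\Sigma\cup\partial\Sigma$ are $\delta$--slim, and choose $t_0$ so that $c(t_0)$ has distance more than $\delta$ from the ray $[p,\eta)$. For $t\ge t_0$, the ray $[c(t),\eta)$ passes within $\delta$ of $c(t_0)$. So for every $t\ge0$, the ray $[c(t),\eta)$ meets the closed ball $B$ of radius $t_0+\delta$ about $p$.

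The number of walls separating a chamber containing $p$ from a chamber containing $c(t)$ tends to infinity with $t$. Boundedly many of these meet $B$ or contain $c(t)$. So there are a reflection $u$ and a time $t$ such that $\Sigma^u$ misses $B\cup\{c(t)\}$ and separates $B$ from $c(t)$. Let $q$ be a point where $c$ meets $\Sigma^u$ before time $t$. Both $P$ and $u$ fix $q$, so they generate a finite group. The ray $[q,\xi)$ contains $c(t)$, and the ray $[q,\eta)$ meets $B$. By \eqref{eq:side}, $\xi$ and $\eta$ lie on opposite sides of $\Lambda_u$.
\end{proof}

\section{Walls and chambers for deformed actions}\label{sec:walls}

Let $G$ be as in Theorem \ref{thm:main} and let $W<G$ be a Coxeter group of finite index, so that $\partial W=\partial G=S^n$. We may discard the finite irreducible factors of $W$. Then $W$ has no nontrivial finite normal subgroup, because the smallest parabolic subgroup containing such a subgroup is finite and normal, hence a direct factor. The kernel of the boundary action is finite, so we may work under the following assumption until the end of Section \ref{sec:equi}.

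\begin{assumption}\label{ass:faithful}
$W$ is a hyperbolic Coxeter group acting faithfully on $\partial W=S^n$.
\end{assumption}

It follows that the sets $U_r^\pm$ are nonempty. So is $\Lambda_r$, since $S^n$ is connected.

In this section we fix $\rho\in\cE(W)$ and a cellular semi-conjugacy $h$, and write $F_r=\fix(\rho(r))$. The set $h^{-1}(\Lambda_r)$ separates the sphere, but may be much larger than $F_r$. We first show that $F_r$ separates the sphere in the same way.

\begin{lemma}\label{lem:walls}
For each reflection $r$, the set $S^n-F_r$ has exactly two components. They can be labeled $V_r^+$ and $V_r^-$ so that $h^{-1}(U_r^\pm)\subset V_r^\pm$.
\end{lemma}

\begin{proof}
Let $L=h^{-1}(\Lambda_r)$, so $F_r\subset L$. For $\xi\in\Lambda_r$ the set $h^{-1}(\xi)$ is acyclic and $\rho(r)$--invariant. By \ref{S1}, $h^{-1}(\xi)\cap F_r$ is acyclic too. By the Vietoris--Begle theorem, both $h\from L\to\Lambda_r$ and $h\from F_r\to\Lambda_r$ induce isomorphisms on cohomology. Hence so does the inclusion $F_r\subset L$. By naturality of Alexander duality,
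\[
\widetilde H_0(S^n-L)\to\widetilde H_0(S^n-F_r)
\]
is an isomorphism. So distinct components of $S^n-L$ lie in distinct components of $S^n-F_r$. The first of these sets is the disjoint union of the nonempty open sets $h^{-1}(U_r^\pm)$, and the second has at most two components by \ref{S2}. The lemma follows.
\end{proof}

The labels are equivariant: if $wU_r^+=U_{wrw^{-1}}^\pm$, then $\rho(w)V_r^+=V_{wrw^{-1}}^\pm$ with the same sign. In particular $\rho(r)$ exchanges $V_r^+$ and $V_r^-$. By \ref{S3}, $\rho(r)$ reverses orientation.

Now let $P<W$ be a finite reflection subgroup with canonical generating set $T$, and let $R$ be the set of reflections of $W$ lying in $P$. Define
\[
C=\bigcap_{r\in R}(V_r^+\cup F_r),\qquad T(x)=\{s\in T\mid x\in F_s\}.
\]
The set $C$ is closed. The next lemma is familiar for locally linear actions \cite[Chapter 10]{DavisBook}. Since our walls may be wild, we give the proof.

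\begin{lemma}\label{lem:chamber}
Every $\rho(P)$--orbit meets $C$ exactly once. The stabilizer in $P$ of a point $x\in C$ is $P_{T(x)}$.
\end{lemma}

\begin{proof}
Let $Z$ be the union of the sets $F_r\cap F_{r'}$ over distinct $r,r'\in R$. Each $\rho(rr')$ preserves orientation and has finite order, and it is nontrivial by Assumption \ref{ass:faithful}. Applying \ref{S3} finitely many times, we see that $S^n-Z$ is connected and dense.

We check that $C-Z$ is nonempty. By \ref{S3} there is a point $\zeta\in\partial W$ outside $\bigcup_{r\in R}\Lambda_r$. Take a ray to $\zeta$ that misses the walls $\Sigma^r$, $r\in R$, and say it starts in the chamber of $ao$, where $a\in W$. Choose $w\in P$ to minimize $\ell(wa)$. No wall $\Sigma^r$ with $r\in R$ separates $o$ from $wao$, so $w\zeta\in\bigcap_{r\in R}U_r^+$. Thus $h^{-1}(w\zeta)\subset C-Z$.

Next, $\rho(P)C$ contains a neighborhood of each $x\in C-Z$. This is clear if $x$ lies in no $F_r$ with $r\in R$. Otherwise it lies in exactly one such $F_r$, and has a $\rho(r)$--invariant neighborhood contained in $V_{r'}^+$ for all $r'\in R-\{r\}$. This neighborhood lies in $C\cup\rho(r)C$. So $\rho(P)C-Z$ is nonempty, open and closed in $S^n-Z$. Since $\rho(P)C$ is closed and $S^n-Z$ is connected and dense, $\rho(P)C=S^n$.

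Finally, suppose that $w\in P$ and that $x$ and $\rho(w)x$ both lie in $C$. We show by induction on $\ell_T(w)$ that $w\in P_{T(x)}$, which finishes the proof. If $w\neq1$, choose $s\in T$ with $\ell_T(sw)<\ell_T(w)$. By \eqref{eq:dyer} we have $wU^+_{w^{-1}sw}=U_s^-$, so $\rho(w)C\subset V_s^-\cup F_s$. Hence $\rho(w)x\in F_s$, and $\rho(sw)x=\rho(w)x\in C$. By induction $sw\in P_{T(x)}$. Therefore $x=\rho(sw)x=\rho(w)x\in F_s$, so $s\in T(x)$ and $w\in P_{T(x)}$.
\end{proof}

\section{Fixed points of finite reflection subgroups persist}\label{sec:fixed}

The goal of this section is the following statement. Smith theory would suffice if $P$ were a $p$--group. For general $P$ we use the chamber structure.

\begin{proposition}\label{prop:persist}
Suppose that $\rho_k\in\cE(W)$ converge to an action $\rho$. Let $P<W$ be a finite reflection subgroup, and let $y$ be fixed by $\rho(P)$. Then there are points $z_k\to y$, defined for all large $k$, such that $z_k$ is fixed by $\rho_k(P)$.
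\end{proposition}

For the next two lemmas we fix a single action in $\cE(W)$, omit it from the notation, and let $P$, $T$, $C$ and $F_s$ be as in Section \ref{sec:walls}. For $D\subset C$ and $A\subset T$, put $D^A=D\cap\bigcup_{s\in A}F_s$.

\begin{lemma}\label{lem:split}
Let $K\subset B\subset K'$ be compact subsets of $S^n$, where $B$ is a ball and $K,K'$ are $P$--invariant. Let $D=K\cap C$ and $D'=K'\cap C$. For every nonempty $A\subset T$, the restriction $H^*(D',(D')^A)\to H^*(D,D^A)$ is zero.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:chamber} and compactness, $D\to K/P$ is a homeomorphism. Let $\pi\from K\to D$ be the resulting folding map. It is closed with finite fibers, so $H^*(K)=H^*(D;\pi_*\bF_2)$. A section of $\pi_*\bF_2$ over $O\subset D$ is a locally constant function on $PO$. Let $\mathcal F$ be the sheaf of locally constant $\bF_2$--valued functions on $D$ that vanish on $D^A$, so that $H^*(D;\mathcal F)=H^*(D,D^A)$. Define $\iota\from\mathcal F\to\pi_*\bF_2$ and $\tau\from\pi_*\bF_2\to\mathcal F$ by
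\[
(\iota f)(z)=\begin{cases} f(\pi z)&\text{if } z\in P_{T-A}D,\\ 0&\text{otherwise,}\end{cases}
\qquad\qquad
(\tau f)(x)=\sum_{w\in P_A}f(wx).
\]

We check that $\iota f$ is constant near a point $z=wx$, where $x\in D$. If $x\in D^A$, then $f\circ\pi$ vanishes near $z$. If $x\notin D^A$, then $T(x)\subset T-A$. The translates $w'D$ containing $z$ are those with $w'\in wP_{T(x)}$, and a neighborhood of $z$ in $K$ meets no others. The coset $wP_{T(x)}$ is either contained in $P_{T-A}$ or disjoint from it. So this neighborhood is either contained in $P_{T-A}D$ or disjoint from it, as required. The function $\tau f$ is locally constant. It vanishes on $D^A$, since if $s\in A$ fixes $x$ then the terms indexed by $w$ and $ws$ cancel.

If $x\notin D^A$ and $w\in P_A$, then $wx\in P_{T-A}D$ only when $w\in P_A\cap P_{T-A}=\{1\}$. Hence $\tau\iota=\id$. Also $\tau$ kills constant functions, since $|P_A|$ is even.

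The same formulas define $\iota$ and $\tau$ for $K'$, compatibly with restriction. Given $\alpha\in H^q(D',(D')^A)$, we obtain $\alpha|_D=\tau_*\big((\iota_*\alpha)|_K\big)$. Restriction from $K'$ to $K$ factors through $H^q(B)$. So $(\iota_*\alpha)|_K$ is zero if $q>0$, and is a constant function if $q=0$. In both cases $\alpha|_D=0$.
\end{proof}

\begin{lemma}\label{lem:nest}
Let $m=|T|$. Suppose that $B_0,\ldots,B_{2^m}$ are closed balls in $S^n$ with $PB_i\subset B_{i+1}$ for all $i<2^m$. Then $P$ fixes a point of $B_{2^m}$.
\end{lemma}

\begin{proof}
For $0\le i<2^m$ let $D_i=PB_i\cap C$. For $J\subset T$ let $F_J=\bigcap_{s\in J}F_s$, with $F_\emptyset=S^n$. For disjoint $J,A\subset T$ with $A\neq\emptyset$, let
\[
M_i(J,A)=H^*(D_i\cap F_J,\ D_i^A\cap F_J).
\]

\begin{claim*}
The restriction $M_{i+2^{|J|}}(J,A)\to M_i(J,A)$ is zero whenever $i+2^{|J|}<2^m$.
\end{claim*}

We use induction on $|J|$. The case $J=\emptyset$ is Lemma \ref{lem:split}, applied to $PB_i\subset B_{i+1}\subset PB_{i+1}$. Let $s\in T-(J\cup A)$. The sequence of the triple $(D_i\cap F_J,\ D_i^{A\cup\{s\}}\cap F_J,\ D_i^A\cap F_J)$, together with excision, gives an exact sequence
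\[
M_i(J,A)\longrightarrow M_i(J\cup\{s\},A)\longrightarrow M_i(J,A\cup\{s\}),
\]
in which the second map raises degree by one. It is compatible with restriction in $i$. Put $e=2^{|J|}$ and take $\alpha\in M_{i+2e}(J\cup\{s\},A)$. By the inductive hypothesis for $(J,A\cup\{s\})$, the restriction of $\alpha$ to level $i+e$ comes from $M_{i+e}(J,A)$. By the inductive hypothesis for $(J,A)$, its further restriction to level $i$ is zero. This proves the claim.

Write $T=\{s_1,\ldots,s_m\}$ and $J_j=\{s_1,\ldots,s_j\}$. We show that $D_{2^j-1}\cap F_{J_j}$ is nonempty for $0\le j\le m$. For $j=0$ this holds because every orbit meets $C$. If it held for $j$ and failed for $j+1$, then the constant function $1$ would be a class in $M_{2^{j+1}-1}(J_j,\{s_{j+1}\})$ with nonzero restriction to level $2^j-1$, contrary to the claim. Taking $j=m$ gives a point fixed by $P$ in $D_{2^m-1}\subset B_{2^m}$.
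\end{proof}

The number of balls in this lemma does not depend on the action, so it can be applied along a sequence.

\begin{proof}[Proof of Proposition \ref{prop:persist}]
Let $\epsilon>0$ be small and $m=|T|$. Since $P$ is finite and $\rho(P)$ fixes $y$, we can choose closed round balls $B_{2^m},\ldots,B_0$ about $y$, in that order, so that $B_{2^m}$ has radius $\epsilon$ and $\rho(P)B_i$ lies in the interior of $B_{i+1}$. For all large $k$ we then have $\rho_k(P)B_i\subset B_{i+1}$ for every $i$. By Lemma \ref{lem:nest}, $\rho_k(P)$ fixes a point within $\epsilon$ of $y$. We may therefore take $z_k$ to be a fixed point of $\rho_k(P)$ nearest to $y$.
\end{proof}

\section{Limits of semi-conjugacies}\label{sec:equi}

\subsection{Equicontinuity}

\begin{proposition}\label{prop:equi}
Suppose that $\rho_k\in\cE(W)$ converge to an action $\rho$, and let $h_k$ be a cellular semi-conjugacy for $\rho_k$. Then the family $\{h_k\}$ is equicontinuous.
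\end{proposition}

\begin{proof}
Suppose not. After passing to a subsequence, there are a point $y$ and sequences $x_k\to y$ and $x_k'\to y$ such that $h_k(x_k)$ and $h_k(x_k')$ have distinct limits. Among the finite reflection subgroups of $W$ that fix $y$ under $\rho$, choose one, $P$, of largest order. It may be trivial.

By Proposition \ref{prop:persist} there are points $z_k\to y$ fixed by $\rho_k(P)$. Each $h_k(z_k)$ is fixed by $\rho_0(P)$. Passing to a further subsequence, $h_k(z_k)$ converges to a point $\xi$ fixed by $\rho_0(P)$. Exchanging $x_k$ with $x_k'$ if necessary, we have $h_k(x_k)\to\eta\neq\xi$.

Let $u$ be the reflection given by Lemma \ref{lem:enlarge}. Since the sets $U_u^\pm$ are open, for large $k$ one of $h_k(z_k),h_k(x_k)$ lies in $U_u^+$ and the other lies in $U_u^-$. By Lemma \ref{lem:walls}, the short round arc from $z_k$ to $x_k$ contains a fixed point of $\rho_k(u)$. These arcs shrink to $y$, so $\rho(u)$ fixes $y$. Thus $\langle P,u\rangle$ is a finite reflection subgroup fixing $y$ under $\rho$. It is larger than $P$, because $\rho_0(u)$ does not fix $\xi$. This contradicts the choice of $P$.
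\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{prop:unique}
Each $\rho\in\cE(W)$ has only one cellular semi-conjugacy.
\end{proposition}

\begin{proof}
Let $h$ and $h'$ be two of them, and let $r$ be a reflection. By Lemma \ref{lem:walls}, each of $h,h'$ labels the two components of $S^n-F_r$ with signs. We first show that the labelings agree.

Choose an element of infinite order in $W$ with both fixed points in the nonempty open set $U_r^-$. A large power $w$ of it takes the compact set $U_r^+\cup\Lambda_r$ into $U_r^-$. With the labels given by $h$, we have $h(V_r^+\cup F_r)\subset U_r^+\cup\Lambda_r$. In particular
\[
\rho(w)F_r\subset h^{-1}(U_r^-)\subset V_r^-.
\]
So the negative component is the one containing the nonempty set $\rho(w)F_r$. The same description holds for $h'$, and the labelings agree.

Now suppose that $h(x)\ne h'(x)$ for some $x$. By Lemma \ref{lem:enlarge}, with $P$ trivial, there is a reflection $u$ with one of these points in $U_u^+$ and the other in $U_u^-$. Then $x\in V_u^+\cap V_u^-$, which is impossible.
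\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $W<G$ be as in Section \ref{sec:walls}. A cellular semi-conjugacy for an action of $G$ is also one for its restriction to $W$. So by Proposition \ref{prop:unique}, each $\rho\in\cE(G)$ has a unique cellular semi-conjugacy $h_\rho$.

Suppose that $\rho_k\in\cE(G)$ converge to an action $\rho$. By Proposition \ref{prop:equi} and the Arzel\`a--Ascoli theorem, every subsequence of $(h_{\rho_k})$ has a further subsequence converging uniformly to some map $h$. Any such $h$ lies in the closure of $\Homeo_+(S^n)$ and satisfies $h\rho(g)=\rho_0(g)h$ for all $g\in G$. Hence $\rho\in\cE(G)$ and $h=h_\rho$. This shows that $\cE(G)$ is closed and that $h_{\rho_k}\to h_\rho$. By Proposition \ref{prop:open}, $\cE(G)$ is also open and path connected. It is therefore the connected component of $\rho_0$. \qed

\section{Deformations that create fixed points}\label{sec:fail}

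We return to a general hyperbolic group $G$ with sphere boundary.

\begin{definition}
A subgroup $Q<G$ is \emph{pinchable in $G$} if $\rho_0$ can be joined by a path in $\Hom(G,\Homeo(\partial G))$ to a non-minimal action under which $Q$ fixes a point.
\end{definition}

Suppose that $Q$ is non-elementary and pinchable, and let $\rho_1$ be the end of such a path. Since $Q$ fixes no point under $\rho_0$, there is no equivariant map from $\rho_1$ to $\rho_0$. Since factors of the minimal action $\rho_0$ are minimal, $\rho_1$ is not a factor of $\rho_0$ either. So to prove Theorem \ref{thm:fail} it suffices to find non-elementary pinchable subgroups. By Proposition \ref{prop:open}, we are free to start our paths at any point of $\cE(G)$.

\subsection{Fibered $3$--manifolds}

\begin{proposition}\label{prop:fibered}
Let $Q$ be the fundamental group of a closed orientable hyperbolic $3$--manifold that fibers over the circle. Then $Q$ is pinchable in itself.
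\end{proposition}

\begin{proof}
We recall the construction of Cannon and Thurston \cite{CT}; see also \cite[Section 4]{BM}. Let $D$ be the closed disk obtained by adding the circle at infinity to the universal cover of the fiber. Deck transformations and a lift of the pseudo-Anosov monodromy generate an action of $Q$ on $D$, which preserves the stable and unstable foliations. Gluing two copies of $D$ along the boundary gives an action $\sigma$ of $Q$ on a $2$--sphere, preserving each copy. Collapse the closure of each stable leaf in one copy and of each unstable leaf in the other, where a singular leaf is taken with all of its prongs. The theorem of Cannon and Thurston identifies the quotient equivariantly with $\partial\bH^3=\partial Q$.

The quotient map is a surjection between $2$--spheres with connected point preimages, so it is a near-homeomorphism \cite{Youngs}. Identify the double of $D$ with $S^2$ so that this map has degree one. Then $\sigma\in\cE(Q)$.

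We now apply the Alexander trick to the whole action on one copy of $D$, viewed as the unit disk. For $t\in[0,1]$ and $z\in D$, set
\[
\sigma_t(g)(z)=\mu\cdot\sigma(g)(z/\mu),\qquad \mu=\max\{1-t,|z|\},
\]
where the value is $0$ if $\mu=0$. On the disk $|z|\le 1-t$ this is a rescaled copy of $\sigma$, and on each larger circle it is a rescaled copy of the action on $\partial D$. So $\sigma_t$ is an action on $D$ which agrees with $\sigma$ on $\partial D$. It is jointly continuous in $(t,z)$, since $|\sigma_t(g)(z)|\le\mu$. Extending by $\sigma$ over the other copy, we get a path from $\sigma_0=\sigma$ to an action $\sigma_1$ under which all of $Q$ fixes the center of $D$.
\end{proof}

\subsection{Raising the dimension}

\begin{proposition}\label{prop:raise}
Let $M=\bH^{n+1}/G$ be a closed hyperbolic manifold, $n\geq 3$, and let $H<G$ be the fundamental group of a closed, connected, embedded, totally geodesic hypersurface. If $Q<H$ is pinchable in $H$, then it is pinchable in $G$.
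\end{proposition}

\begin{proof}
We thicken each translate of $\partial H$ to an annulus, and run the given deformation inside the annuli.

Let $g_1=1,g_2,\ldots$ represent the cosets in $G/H$, and let $L_i=g_i\partial H\subset S^n$. The lifts of the hypersurface form a locally finite family of hyperplanes, any two at positive distance. So the $L_i$ are pairwise disjoint round $(n-1)$--spheres, and $\diam L_i\to0$. Let $O_i^+$ and $O_i^-$ be the components of $S^n-L_i$, and define
\[
X=\{(x,v_1,v_2,\ldots)\in S^n\times[-1,1]^{\bN}\mid v_i=\pm1\text{ whenever }x\in O_i^\pm\}.
\]
This is a compact space, with metric $d(x,x')+\sum_i2^{-i}|v_i-v_i'|$. Define an action $\hat\rho$ of $G$ on $X$ by $\hat\rho(g)(x,(v_i))=(gx,(v_j'))$, where $v_j'=\pm v_i$ if $gO_i^+=O_j^\pm$. The projection $\pi\from X\to S^n$ is equivariant.

\medskip\noindent\textit{The action $\hat\rho$ lies in $\cE(G)$.}
Define $X_m$ in the same way using only the coordinates $(x,v_1,\ldots,v_m)$. Then $X_0=S^n$ and $X$ is the inverse limit of the $X_m$. The map $X_{m-1}\to S^n$ is a homeomorphism over a neighborhood of $L_m$. Thus $X_m$ is obtained by cutting $X_{m-1}$ along a bicollared copy of $L_m$ and inserting $L_m\times[-1,1]$, and the map $X_m\to X_{m-1}$ collapses the inserted intervals. Squeezing the inserted annulus into a thin bicollar shows that this map is a near-homeomorphism. By Brown's theorem \cite{Brown,Ancel}, if the bonding maps of an inverse sequence of compact metric spaces are near-homeomorphisms, then so are the projections from the limit. We may therefore identify $X$ with $S^n$ in such a way that $\pi$ is a near-homeomorphism of degree one. So $\hat\rho\in\cE(G)$.

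\medskip\noindent\textit{Deforming $\hat\rho$.}
Let $A_i=\pi^{-1}(L_i)$. For $j\ne i$ the coordinate $v_j$ is constant on $A_i$, because $L_i$ is connected and misses $L_j$. So the coordinates $(x,v_i)$ identify $A_i$ with $L_i\times[-1,1]$, and
\begin{equation}\label{eq:null}
\diam A_i\le\diam L_i+2^{1-i}\longrightarrow0.
\end{equation}
The annuli $A_i$ are pairwise disjoint, and the subsets $A_i^\circ=\{|v_i|<1\}\subset A_i$ are open in $X$. An element $a\in H$ acts on $A_1$ by $(x,v)\mapsto(ax,\theta(a)v)$, where $\theta\from H\to\{\pm1\}$ records whether $a$ exchanges the sides of $L_1$.

Let $\sigma_t$ be a path of actions of $H$ on $L_1=\partial H$ such that $\sigma_0$ is the boundary action and $\sigma_1(Q)$ fixes a point $x_0$. The formula
\[
\alpha_t(a)(x,v)=\big(\sigma_{t(1-|v|)}(a)x,\ \theta(a)v\big)
\]
defines a path of actions of $H$ on $A_1$. It agrees with $\hat\rho$ when $t=0$ or $|v|=1$. For $g\in G$, let $\hat\rho_t(g)$ equal $\hat\rho(g)$ outside $\bigcup_iA_i$, and set
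\[
\hat\rho_t(g)|_{A_i}=\hat\rho(g_j)\circ\alpha_t(g_j^{-1}gg_i)\circ\hat\rho(g_i)^{-1},\qquad\text{where } gL_i=L_j.
\]
Each $\hat\rho_t$ is an action of $G$ by bijections, and $\hat\rho_0=\hat\rho$.

To check continuity, fix $g$ and put $f_t=\hat\rho(g)^{-1}\hat\rho_t(g)$. This map preserves each $A_i$ and is the identity outside $\bigcup_iA_i^\circ$. The map equal to $f_t$ on $A_1\cup\cdots\cup A_m$ and to the identity elsewhere is jointly continuous on $[0,1]\times X$. By \eqref{eq:null}, these maps converge uniformly to $f_t$ as $m\to\infty$. So $\hat\rho_t$ is a continuous path of actions by homeomorphisms.

The group $\hat\rho_1(Q)$ fixes $(x_0,0)\in A_1$. The set $\bigcup_iA_i^\circ$ is a nonempty, proper, invariant open subset of $X$, so $\hat\rho_1$ is not minimal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fail}}
Let $\Gamma<\Isom(\bH^{n+1})$ be one of the listed lattices. Recall that a subgroup is \emph{separable} if it is an intersection of finite index subgroups. We first check that there are totally geodesic subspaces
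\[
\Pi_3\subset\Pi_4\subset\cdots\subset\Pi_{n+1}=\bH^{n+1},\qquad\dim\Pi_j=j,
\]
such that the stabilizer $H_j$ of $\Pi_j$ in $\Gamma$ acts cocompactly on $\Pi_j$, and every finite index subgroup of $H_j$ is separable in $\Gamma$.

In case \eqref{it:three} there is nothing to check. In case \eqref{it:refl}, take the subspaces spanned by a flag of faces of the fundamental polytope. Each is the fixed set of a finite subgroup, so its stabilizer acts on it cocompactly. Quasi-convex subgroups of hyperbolic Coxeter groups are separable by \cite{HW}. In case \eqref{it:arith}, $\Gamma$ is commensurable with the integral orthogonal group of an anisotropic quadratic form over a totally real number field, of signature $(n+1,1)$ at one real place and definite at the others. Diagonalize the form and take a flag of coordinate subspaces containing the negative direction. The restricted forms are of the same kind, so the stabilizers act cocompactly. Geometrically finite subgroups of $\Gamma$ are separable by \cite{BHW}. Case \eqref{it:arith} occurs for every $n\geq 2$, for instance with the form $x_1^2+\cdots+x_{n+1}^2-\sqrt2\,x_0^2$.

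These properties pass to finite index subgroups, so by Selberg's lemma we may assume that $\Gamma$ is torsion-free. By cocompactness, the elements $g\in\Gamma$ with $g\Pi_j\cap\Pi_j\neq\emptyset$ form finitely many double cosets of $H_j$. By separability, some finite index subgroup $\Gamma_j<\Gamma$ contains $H_j$ and misses the other double cosets in this list. By Agol's virtual fibering theorem \cite{Agol}, $H_3$ has a finite index subgroup $H_3'$ such that $\Pi_3/H_3'$ is orientable and fibers over the circle. By separability again, some finite index subgroup $\Gamma'<\Gamma$ satisfies $\Gamma'\cap H_3=H_3'$.

Let $G=\Gamma'\cap\bigcap_j\Gamma_j$ and $G_j=G\cap H_j$. Any $g\in G$ with $g\Pi_j\cap\Pi_j\ne\emptyset$ lies in $G_j$. It follows that $G_3<\cdots<G_{n+1}=G$, and that $\Pi_j/G_j$ is an embedded totally geodesic hypersurface in $\Pi_{j+1}/G_{j+1}$. The manifold $\Pi_3/G_3$ finitely covers $\Pi_3/H_3'$, so it is orientable and fibered. By Proposition \ref{prop:fibered}, $G_3$ is pinchable in itself. Applying Proposition \ref{prop:raise} $n-2$ times shows that it is pinchable in $G$. Since $G_3$ is non-elementary, the theorem follows. \qed

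\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013).

\bibitem{Ancel} F.~D. Ancel, \emph{An alternative proof of M.~Brown's theorem on inverse sequences of near homeomorphisms}, Geometric topology and shape theory, Lecture Notes in Math. 1283, Springer, 1987.

\bibitem{BHW} N.~Bergeron, F.~Haglund and D.~T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. \textbf{83} (2011).

\bibitem{Borel} A.~Borel et al., \emph{Seminar on transformation groups}, Ann. of Math. Studies 46, Princeton, 1960.

\bibitem{BM} J.~Bowden and K.~Mann, \emph{$C^0$ stability of boundary actions and inequivalent Anosov flows}, arXiv:1909.02324.

\bibitem{Bredon} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{Brown} M.~Brown, \emph{Some applications of an approximation theorem for inverse limits}, Proc. Amer. Math. Soc. \textbf{11} (1960).

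\bibitem{Bugaenko} V.~O. Bugaenko, \emph{Arithmetic crystallographic groups generated by reflections, and reflective hyperbolic lattices}, Adv. Soviet Math. \textbf{8} (1992).

\bibitem{CT} J.~W. Cannon and W.~P. Thurston, \emph{Group invariant Peano curves}, Geom. Topol. \textbf{11} (2007).

\bibitem{CINS} C.~Connell, M.~Islam, T.~Nguyen and R.~Spatzier, \emph{Boundary actions of lattices and $C^0$ local semi-rigidity}, arXiv:2303.00543.

\bibitem{Davis87} M.~W. Davis, \emph{The homology of a space on which a reflection group acts}, Duke Math. J. \textbf{55} (1987).

\bibitem{DavisBook} M.~W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton, 2008.

\bibitem{Doucha} M.~Doucha, \emph{Shadowing of actions of hyperbolic groups on their boundaries}, arXiv:2405.04905.

\bibitem{Dyer} M.~Dyer, \emph{Reflection subgroups of Coxeter systems}, J. Algebra \textbf{135} (1990).

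\bibitem{EK} R.~D. Edwards and R.~C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. \textbf{93} (1971).

\bibitem{Gromov} M.~Gromov, \emph{Hyperbolic groups}, Essays in group theory, MSRI Publ. 8, Springer, 1987.

\bibitem{HW} F.~Haglund and D.~T. Wise, \emph{Coxeter groups are virtually special}, Adv. Math. \textbf{224} (2010).

\bibitem{JS} T.~Januszkiewicz and J.~\'Swi\c{a}tkowski, \emph{Hyperbolic Coxeter groups of large dimension}, Comment. Math. Helv. \textbf{78} (2003).

\bibitem{Kim} S.~Kim, \emph{Local $C^0$-semi-rigidity of meandering-hyperbolic actions}, arXiv:2607.22216.

\bibitem{Kirby} R.~C. Kirby, \emph{Stable homeomorphisms and the annulus conjecture}, Ann. of Math. \textbf{89} (1969).

\bibitem{LM} G.-S. Lee and L.~Marquis, \emph{Anti-de Sitter strictly GHC-regular groups which are not lattices}, arXiv:1708.02101.

\bibitem{Mann} K.~Mann, \emph{Spaces of surface group representations}, Invent. Math. \textbf{201} (2015).

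\bibitem{MM} K.~Mann and J.~F. Manning, \emph{Stability for hyperbolic groups acting on boundary spheres}, arXiv:2104.01269.

\bibitem{MMW} K.~Mann, J.~F. Manning and T.~Weisman, \emph{Stability of hyperbolic groups acting on their boundaries}, arXiv:2206.14914.

\bibitem{MMW2} K.~Mann, J.~F. Manning and T.~Weisman, \emph{Topological stability of relatively hyperbolic groups acting on their boundaries}, arXiv:2402.06144.

\bibitem{Matsumoto} S.~Matsumoto, \emph{Some remarks on foliated $S^1$ bundles}, Invent. Math. \textbf{90} (1987).

\bibitem{NW} T.~Nguyen and T.~Weisman, \emph{Stability for boundary actions of cocompact lattices in Euclidean buildings}, arXiv:2607.14668.

\bibitem{Quinn} F.~Quinn, \emph{Ends of maps III: dimensions 4 and 5}, J. Differential Geom. \textbf{17} (1982).

\bibitem{Youngs} J.~W.~T. Youngs, \emph{Homeomorphic approximations to monotone mappings}, Duke Math. J. \textbf{15} (1948).

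\end{thebibliography}

\end{document}
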